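# In which genera is the Gieseker–Petri locus a divisor?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bruno and Sernesi that the Petri loci $GP^r_{g,d}\subset\mathcal M_g$ with $d\le g-1$ and non-negative Brill–Noether number have pure codimension one. We then determine all genera in which the full Gieseker–Petri locus has pure codimension one. There are finitely many, and the largest is $119$. Components of every codimension occur.

## 1. Introduction

We work over $\mathbb C$, assume $g\ge3$, and often write line bundles additively. The *Petri map* of a line bundle $L$ on a smooth projective curve $C$ of genus $g$ is the multiplication
$$\mu_L:H^0(L)\otimes H^0(K_C-L)\to H^0(K_C).$$
The *Gieseker–Petri locus* $GP_g\subset\mathcal M_g$ consists of the curves on which some $\mu_L$ is not injective. It is a proper closed subset [Gi]. It is the union, over $0<2r\le d\le g-1$, of the closed sets
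$$GP^r_{g,d}=\{[C]:\ \mu_L \text{ is not injective on } V\otimes H^0(K_C-L)\text{ for some }(L,V)\in G^r_d(C)\}.$$
Put $\rho=g-(r+1)(g-d+r)$. If $\rho<0$, then $GP^r_{g,d}$ is the Brill–Noether locus $\mathcal M^r_{g,d}$ of curves with a $g^r_d$.

### Previous results

Farkas [Fa] showed that $GP^r_{g,d}$ has a divisorial component when $\rho\ge0$. Bruno and Sernesi [BS] conjectured that it then has pure codimension one. They proved this away from the curves with a $g^{r+1}_d$, which gives information only if $\rho(g,r+1,d)<0$. Lelli-Chiesa [LC2] records the conjecture as open except for $\rho=0$ and for $GP^1_{g,g-1}$ [Te].

The whole locus $GP_g$ was also conjectured to have pure codimension one (see [CFM]). This holds for $g\le8$ by Castorena [Ca] and for $g\le13$ by Lelli-Chiesa [LC1]. Lelli-Chiesa [LC2] disproved it in genus $18$, where $\mathcal M^3_{18,16}$ is a component of codimension two. She left the genera $14\le g\le17$ open and suggested that counterexamples should exist in infinitely many genera. To my knowledge, no other genus has been decided.

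Auel, Haburcak and Knutsen [AHK] determined the maximal Brill–Noether loci. Their theorem does not address containment in Petri loci with $\rho\ge0$.

### New results

**Theorem A.** *If $0<2r\le d\le g-1$ and $\rho\ge-1$, then every irreducible component of $GP^r_{g,d}$ has codimension one in $\mathcal M_g$.*

The case $\rho=-1$ is due to Steffen [St].

Call a pair of integers $(a,b)$ **admissible in genus $g$** if $c:=ab-g$ satisfies
$$2\le c\le\min(a-2,\ b-a+1).$$

**Theorem B.**

1. *Let $(a,b)$ be admissible. There is a curve $C$ of genus $g$ with a line bundle $L$ such that $h^0(L)=a$, $h^1(L)=b$, and $L$ and $K_C-L$ are the only line bundles on $C$ with non-injective Petri map. Exactly one component of $GP_g$ passes through $[C]$. It is a component of $\mathcal M^{a-1}_{g,\,g-1+a-b}$ and has codimension $c$.*
2. *Conversely, every component of $GP_g$ of codimension at least two is a component of $\mathcal M^{a-1}_{g,\,g-1+a-b}$ for some admissible $(a,b)$.*

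**Theorem C.** *The locus $GP_g$ has pure codimension one if and only if $g\le17$ or*
$$g\in\{19,20,21,23,24,25,27,29,31,35,36,39,41,44,49,55,59,65,71,119\}.$$
*For each $k\ge2$, the smallest genus in which $GP_g$ has a component of codimension $k$ is $2(k+1)^2$.*

Lelli-Chiesa's example is the smallest admissible pair, $(4,5)$. We make no claim about the irreducibility of the Brill–Noether loci in Theorem B.

### Method

The first-order computation in the proof of Theorem B(1) is in the spirit of an argument that Keneshlou and Schreyer [KS] used for hexagonal curves of genus $11$. They certify a component of a locus in moduli from a single curve on a well-chosen surface. The special series on that curve index the local branches, and first-order deformations give linear equations for each branch. Independence of these equations gives the dimension.

They use rational surfaces and computer algebra. To treat all genera at once, we use K3 surfaces and Lazarsfeld–Mukai bundles [La], as in [LC2, AHK]. The main new ingredient is Proposition 5.2.

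Theorem A has a separate proof. It applies the positivity theorem of Fulton and Lazarsfeld to a cone in a jet bundle. Working with jets avoids the restriction in [BS] that $h^0(L)$ be constant.

### Notation

For $1\le a\le b$, put $P_{a,b}=GP^{a-1}_{g,\,g-1+a-b}$. Its Brill–Noether number is $g-ab$. We have $[C]\in P_{a,b}$ if and only if there are:

- a line bundle $L$ of degree $g-1+a-b$;
- subspaces $V\subset H^0(L)$ and $W\subset H^0(K_C-L)$ of dimensions $a$ and $b$;
- a tensor $0\ne\tau\in V\otimes W$ with $\mu_L(\tau)=0$.

Indeed, $h^0(L)\ge a$ implies $h^1(L)\ge b$, and a tensor in $V\otimes H^0(K_C-L)$ has rank at most $a\le b$. The sets $P_{1,b}$ are empty, and only finitely many $P_{a,b}$ are non-empty.

## 2. Proof of Theorem A

We use the following theorem of Fulton and Lazarsfeld ([FL2]; see also [Fu, Theorem 12.1]).

> Let $\mathcal E$ be an ample vector bundle of rank $e$ on a projective scheme. The intersection of a non-empty closed cone of pure dimension $e$ in $\mathcal E$ with the zero section has positive degree.

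The next lemma is a variant, for cones, of Steffen's generalized principal ideal theorem [St].

**Lemma 2.1.** *Let $f:X\to B$ be a smooth projective morphism of relative dimension $n$, with $B$ a smooth variety. Let $\mathcal E$ be a vector bundle on $X$ that is ample on each fibre, and let $s$ be a section. Let $\Sigma\subset\mathcal E$ be a closed subvariety which, locally on $X$, is the product of $X$ with a fixed irreducible cone of codimension $n+1$. Then every component of $Y=f(s^{-1}\Sigma)$ has codimension at most one in $B$.*

*Proof.* Suppose some component has codimension at least two, and let $z$ be a general point of it. There is a smooth locally closed surface in $B$ meeting $Y$ only at $z$. Replace $B$ by this surface. After shrinking it, choose a smooth function $t:B\to\mathbb A^1$ with $t(z)=0$. Let $i:\{0\}\hookrightarrow\mathbb A^1$ be the inclusion.

Now $T=s^{-1}\Sigma$ is non-empty and supported in the fibre $X_z$. If $e$ is the rank of $\mathcal E$, then $\dim\Sigma=e+1$. The section $s$ is a regular embedding with normal bundle $\mathcal E$, so there is a refined class $s^![\Sigma]\in A_1(T)$.

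The function $t$ vanishes on $T_{\rm red}$ and the normal bundle of $i$ is trivial. Hence $i^!s^![\Sigma]=0$ in $A_0(T)$. Refined Gysin maps commute [Fu, Theorem 6.4], so
$$0=s^!i^![\Sigma]=s^![\Sigma_0],\qquad \Sigma_0:=\Sigma\cap\{t=0\}.$$

By definition, $s^![\Sigma_0]$ is the intersection of the zero section with the normal cone of $s^{-1}\Sigma_0$ in $\Sigma_0$. This cone is non-empty of pure dimension $e$. It lies in the restriction of $\mathcal E$ to $s^{-1}\Sigma_0$, which is ample. So $s^![\Sigma_0]$ has positive degree, a contradiction. ∎

Let $2\le a\le b$ and $ab\le g+1$, and put $d=g-1+a-b$. We must show that $P_{a,b}$ has pure codimension one. The question is local. We may therefore work with a family of curves that has a section $\sigma$, over a smooth variety $B$ étale over the moduli stack.

Let $X\to B$ be the relative Picard variety of degree $d$. Let $\mathcal P$ be the Poincaré bundle, normalized to be trivial along $\sigma$. For $n\gg0$, pushing $\mathcal P(n\sigma)\to\mathcal P(n\sigma)|_{n\sigma}$ forward to $X$ gives a map of vector bundles
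$$\gamma:E^0\to E^1,\qquad \operatorname{rk}E^0-\operatorname{rk}E^1=a-b.$$
We need two standard facts ([ACGH, IV.3–4 and VII.2], [FL1]).

* At a point $(C,L)$ we have $\ker\gamma=H^0(L)$ and $\ker\gamma^t=H^0(K_C-L)$. For $\tau$ in their tensor product, the covector $\langle d\gamma,\tau\rangle\in T^*_L\operatorname{Pic}^d(C)=H^0(K_C)$ is $\mu_L(\tau)$, up to sign.
* On each fibre of $X\to B$, the bundle $(E^0)^\vee$ is ample and $E^1$ is an iterated extension of trivial line bundles.

Extensions of ample bundles are ample, so $\mathcal H=\mathcal Hom(E^0,E^1)$ is ample on fibres. Its bundle $\mathcal E$ of relative first jets is an extension
$$0\to\Omega_{X/B}\otimes\mathcal H\to\mathcal E\to\mathcal H\to0.$$
The fibres of $X$ have trivial cotangent bundle. Therefore $\mathcal E$ is also ample on fibres.

In local frames, a point of a fibre of $\mathcal E$ is a tuple of matrices $(\beta;\beta_1,\dots,\beta_g)$. Let $\Sigma$ consist of the tuples for which there are subspaces $V\subset E^0$ and $W\subset(E^1)^\vee$ of dimensions $a$ and $b$, and a tensor $0\neq\tau\in V\otimes W$, such that
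$$\beta(V)=0,\qquad\beta^t(W)=0,\qquad\langle\beta_j,\tau\rangle=0\quad(1\le j\le g).$$
This does not depend on the frames. The terms that the Leibniz rule adds to $\beta_j$ have $\beta$ as a left or right factor, so they pair to zero with $\tau$.

The triples $(V,W,[\tau])$ form an irreducible projective variety. For each triple, the conditions define a linear subspace whose dimension is independent of the triple. So each fibre of $\Sigma$ is a closed irreducible cone.

We compute its codimension on the non-empty open subset where $\dim\ker\beta=a$. Such matrices $\beta$ have codimension $ab$, and they determine $V$ and $W$. The remaining condition says that the map $V\otimes W\to\mathbb C^g$ given by the $\beta_j$ is not injective. Since $ab\le g+1$, this has codimension $g-ab+1$. So $\Sigma$ has codimension $g+1$.

Take $s$ to be the first jet of $\gamma$. The image of $s^{-1}\Sigma$ in $B$ is exactly the preimage of $P_{a,b}$. By Lemma 2.1 its components have codimension at most one. By Gieseker's theorem they have codimension at least one. ∎

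## 3. Proof of Theorem B(2)

**Lemma 3.1.** *Let $2\le a\le b$ and $c=ab-g$.*

1. *If $c\ge b-a+2$, then $P_{a,b}\subset P_{a-1,b-1}$.*
2. *If $a<b$ and $c\ge a-1$, then $P_{a,b}\subset P_{a,b-1}$.*

The argument for (1) is that of [LC2, §2].

*Proof.* Let $(L,V,W)$ exhibit $[C]\in P_{a,b}$, and put $d=\deg L$. The kernel $R$ of $V\otimes W\to H^0(K_C)$ has dimension at least $c$.

(1) Tensors of rank less than $a$ have codimension $b-a+1$ in $V\otimes W$. So $R$ contains a non-zero one. It lies in $V'\otimes W'$ for suitable hyperplanes $V'\subset V$ and $W'\subset W$.

(2) The space $R$ consists of sections of the bundle
$$\ker(V\otimes\mathcal O_C\to L)\otimes(K_C-L).$$
This bundle has rank $a-1$. Its degree is at least $(a-1)(2g-2-d)-d$, which is positive because $d<g-1$. If no non-zero element of $R$ had a zero, the bundle would be trivial, since $\dim R\ge a-1$.

So some $0\ne\tau\in R$ vanishes at a point $x$, which means $\tau\in V\otimes H^0(K_C-L-x)$. The series $(L+x,V)$ shows that $[C]\in P_{a,b-1}$. ∎

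If $c\ge2$ and $(a,b)$ is not admissible, one of the two parts applies. Induction on $a+b$ gives
$$GP_g=\bigcup_{ab\le g+1}P_{a,b}\ \cup\bigcup_{(a,b)\text{ admissible}}P_{a,b}.$$
The first union has pure codimension one by Theorem A. This proves Theorem B(2). ∎

## 4. A K3 surface

In Sections 4–7 we fix an admissible pair and put $p=a-2$ and $q=b-2$. Thus
$$2\le c\le p<q,\qquad c\le q-p+1,\qquad g=pq+2p+2q+4-c.\tag{1}$$
For standard facts on K3 surfaces we refer to [Hu].

**Proposition 4.1.** *There is a projective K3 surface $S$ with $\operatorname{Pic}S=\mathbb ZM\oplus\mathbb ZN$, where*
$$M^2=2p,\qquad N^2=2q,\qquad M\cdot N=m:=(p+1)(q+1)+2-c,$$
*that has the following properties.*

1. *The function $\deg(xM+yN):=x+y$ is a positive multiple of intersection with an ample class. The only effective classes of degree $1$ are $M$ and $N$.*
2. *$M$ and $N$ are globally generated, $h^0(M)=a$, $h^0(N)=b$, and $H^1(M)=H^1(N)=0$.*
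3. *$H^0(S\times S,(M\boxtimes N)\otimes I_\Delta^2)=0$, where $\Delta$ is the diagonal.*

*Proof.* We obtain (3) on an elliptic surface and then deform.

*Step 1: an elliptic surface.* Put $u=a-c>0$. Consider the lattice with basis $F,\Gamma,w$ and
$$F^2=0,\quad F\cdot\Gamma=1,\quad\Gamma^2=-2,\quad w\cdot F=w\cdot\Gamma=0,\quad w^2=-2q(q+u).$$
It is even of signature $(1,2)$, so it is the Picard lattice of a projective K3 surface $S_0$ [Mo, Corollary 2.9]. After applying reflections and a sign, we may assume that $F$ is nef. It then defines an elliptic fibration $\pi:S_0\to\mathbb P^1$.

The lattice $F^\perp=\mathbb ZF\oplus\mathbb Zw$ has no $(-2)$-class, so all fibres are integral. The class $\Gamma$ is effective, hence equal to a section plus some fibres. Since $\Gamma^2=-2$, it is a section.

Put $F'=q\Gamma+(2q+u)F+w$. Then $F'^2=0$, $F'\cdot F=q$ and $F'\cdot\Gamma=u$. In particular $F'$ is effective.

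We claim that $F'$ is nef. Otherwise there is a $(-2)$-curve $R$ with $R\cdot F'<0$. Put $\alpha=R\cdot F>0$. The class $qR-\alpha F'$ lies in $F^\perp$. If $k$ is its $w$-coefficient, computing its square in two ways gives
$$q+\alpha\,(R\cdot F')=k^2(q+u).$$
The left side is less than $q$, so $k=0$. Since $k\equiv-\alpha\pmod q$, we get $\alpha=q$ and $R\cdot F'=-1$. But then $R-F'\in\mathbb ZF$, so $q$ divides $R\cdot F'$. This contradiction proves the claim.

Set
$$M_0=(a-1)F+\Gamma,\qquad N_0=F+F'.$$
These classes have the required intersection numbers. They span a primitive sublattice, because $F,M_0,N_0$ is a basis. The class $N_0$ has positive square and meets every curve positively, so it is ample. Also $H^0(N_0-2F)=0$, because $F'\cdot(N_0-2F)=-q<0$.

*Step 2: property (3) on $S_0$.* Every section of $M_0$ vanishes on $\Gamma$, as one sees by restricting to the fibres. Hence $H^0(M_0)=s_\Gamma\cdot\pi^*H^0(\mathcal O_{\mathbb P^1}(a-1))$, where $s_\Gamma$ is an equation of $\Gamma$. So any section $\tau$ of $M_0\boxtimes N_0$ is $s_\Gamma$ times the pullback of a section $\tau'$ of $\mathcal O(a-1)\boxtimes N_0$ on $\mathbb P^1\times S_0$.

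The map $\pi\times\mathrm{id}$ sends $\Delta$ onto the graph of $\pi$ and is smooth at a general point of $\Delta$. If $\tau$ vanishes doubly along $\Delta$, then $\tau'$ therefore vanishes doubly along the graph. The graph is a divisor of class $\mathcal O(1)\boxtimes F$. So $\tau'$ comes from a section of $\mathcal O(a-3)\boxtimes(N_0-2F)$, and it is zero.

*Step 3: deformation.* Let $(S,M,N)$ be a very general small deformation of $(S_0,M_0,N_0)$. Then $\operatorname{Pic}S=\mathbb ZM\oplus\mathbb ZN$, the class $N$ is ample, and (3) holds by semicontinuity. By the inequalities (1),
$$e:=-(M-N)^2=2(pq+3-c)\ge4q+2.\tag{2}$$

Put $\Theta=(m-2q)M+(m-2p)N$. Both coefficients are positive, and $\Theta\cdot M=\Theta\cdot N=m^2-4pq>0$. So $\Theta$ lies in the positive cone and is proportional to $\deg$. Its orthogonal complement $\mathbb Z(M-N)$ contains no $(-2)$-class.

Hence some element $\nu$ of the Weyl group makes $\nu(\Theta)$ ample. The effective class $\nu(N)$ has the least positive degree with respect to $\nu(\Theta)$. It is therefore an integral curve of positive square, and so it is nef. Since $N$ is ample, this forces $\nu=1$. Thus $\Theta$ is ample.

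An effective divisor of degree $1$ is integral, so its square is at least $-2$. The classes of degree $1$ are $D_t=(1-t)M+tN$ for $t\in\mathbb Z$, and
$$D_t^2=2p(1-t)+2qt-t(t-1)e.$$
This function is concave and positive at $t=0,1$. By the bound on $e$, it is less than $-2$ at $t=-1,2$. This proves property (1).

Finally, $M$ and $N$ are classes of integral curves of positive square. Such classes are globally generated and have no $H^1$ [SD]. Riemann–Roch gives the rest of property (2). ∎

## 5. Sheaves of degree one

Slope stability is taken with respect to $\deg$. The Mukai vector of a sheaf $E$ of rank $r$ is $v(E)=(r,c_1,s)$, where $s=\chi(E)-r$. Its square is $v^2=c_1^2-2rs$. By Mukai [Mu], a stable sheaf has $v^2\ge-2$, and stable sheaves with Mukai vector $v$ form a moduli space of dimension $v^2+2$.

Call a non-zero torsion-free sheaf $E$ **good** if it is globally generated off a finite set and $\operatorname{Hom}(E,\mathcal O_S)=0$. Double duals and non-zero torsion-free quotients of good sheaves are good.

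A good sheaf has effective non-zero $c_1$. Indeed, $r$ general sections give an injection $\mathcal O_S^r\to E^{\vee\vee}$, which would be an isomorphism if $c_1=0$. So $\deg E\ge1$, with equality only if $c_1(E)$ is $M$ or $N$. In these cases we say that $E$ has **type $M$** or **type $N$**.

The next lemma is a standard use of minimal degree; compare [Yo].

**Lemma 5.1.** *Let $E$ have type $M$ or $N$, with $v(E)=(r,c_1,s)$.*

1. *Every subsheaf of smaller rank has degree at most $0$. In particular $E$ is stable.*
2. *If $H^1(E)=0$, then $s\ge1$.*
3. *In type $M$ we have $rs\le p+1$, $r\le p+1$ and $r-s\le p$. In type $N$ we have $rs\le q+1$ and $s-r\le q$.*

*Proof.* (1) The quotient by the saturation of the subsheaf is good, so it has degree at least $1$.

(2) Since $H^2(E)=\operatorname{Hom}(E,\mathcal O_S)^\vee=0$, we have $h^0(E)=r+s$. If $h^0(E)\le r$, then $E$ would be trivial off a finite set, contradicting $c_1\neq0$.

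(3) The bounds on $rs$ restate $v^2\ge-2$. In type $N$ they give $s-r\le q$.

In type $M$, put $j=h^1(E)=\dim\operatorname{Ext}^1(E,\mathcal O_S)$ and form the universal extension
$$0\to\mathcal O_S^j\to\widetilde E\to E\to0.$$
Since $H^1(\mathcal O_S)=0$, sections of $E$ lift to $\widetilde E$, and $\operatorname{Hom}(\widetilde E,\mathcal O_S)=\operatorname{Ext}^1(\widetilde E,\mathcal O_S)=0$. So $\widetilde E$ has type $M$ and $H^1(\widetilde E)=0$. Therefore $s+j\ge1$ and $(r+j)(s+j)\le p+1$. This gives $r\le p+1$ and $r-s\le p$. ∎

**Proposition 5.2.** *Let $\varphi:E_1\to E_2$ be a non-zero map from a sheaf of type $M$ to a sheaf of type $N$. Then $\operatorname{rk}E_1=p+1$ and $E_2\cong N$. Moreover $\varphi$ is surjective, and it is injective on global sections.*

*Proof.* The image $I$ is good, so it has degree at least $1$. By Lemma 5.1(1) it has the same rank as $E_2$, and hence it has type $N$.

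The kernel $J$ has $c_1(J)=M-N$, so it is non-zero of degree $0$. By Lemma 5.1(1) it is slope semistable. Choose a filtration
$$0=J_0\subset J_1\subset\dots\subset J_n=J$$
whose factors are torsion-free and slope stable of degree $0$.

Each $E_1/J_i$ is torsion-free, hence good, and has degree $1$. Its type is $M$ for $i=0$ and $N$ for $i=n$. Choose $i$ such that $Q_1=E_1/J_{i-1}$ has type $M$ and $Q_2=E_1/J_i$ has type $N$. Write $v(Q_1)=(r_1,M,s_1)$ and $v(Q_2)=(r_2,N,s_2)$. Then
$$v(J_i/J_{i-1})=(x,\,M-N,\,-y),\qquad x=r_1-r_2,\quad y=s_2-s_1.$$
Lemma 5.1(3) gives
$$1\le x\le p,\qquad x+y=(r_1-s_1)+(s_2-r_2)\le p+q.$$
Stability of $J_i/J_{i-1}$ gives $2xy-e\ge-2$. By (2), this says
$$xy\ge pq+2-c.\tag{3}$$

Both admissibility inequalities now enter. If $x\le p-1$, then
$$xy\le x(p+q-x)\le(p-1)(q+1)=pq-(q-p+1)\le pq-c.$$
If $x=p$ and $y\le q-1$, then $xy\le pq-p\le pq-c$. Both cases contradict (3). So $x=p$ and $y=q$.

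It follows that $r_1=p+1$, $r_2=1$ and $s_2=q+1$. Thus $Q_2$ is torsion-free of rank one with the Mukai vector of $N$, and so $Q_2\cong N$.

Since $\operatorname{rk}E_1\le p+1$, we have $J_{i-1}=0$. Since $Q_2$ has rank one, the surjection $Q_2\to I$ is an isomorphism. Hence $I\cong N$, and $I\subset E_2\subset E_2^{\vee\vee}\cong N$ gives $I=E_2$. Finally, $J=J_i/J_{i-1}$ is stable of degree $0$ and rank $p\ge2$, so $H^0(J)=0$. ∎

## 6. The Petri maps of a general curve on $S$

Put $H=M+N$. It is globally generated and $H^2=2g-2$. Let $C\in|H|$ be general, with equation $f$, and put $L=M|_C$. Then $C$ is smooth of genus $g$ and $K_C-L=N|_C$. Since $H^1(-M)=H^1(-N)=0$, restriction gives isomorphisms
$$V:=H^0(M)\cong H^0(L),\qquad W:=H^0(N)\cong H^0(K_C-L).$$
Both $L$ and $K_C-L$ are base point free.

**Lemma 6.1.** *Every non-zero $\tau\in\ker\mu_L$ has rank $a$. Moreover, $\tau\notin V\otimes H^0(K_C-L-x)$ for every $x\in C$.*

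*Proof.* Write $\tau=\sum_{i=1}^a s_i\otimes t_i$, where the $s_i$ form a basis of $V$. It suffices to show that the $t_i\in W$ are linearly independent and have no common zero on $S$. On $S$ we have $\sum s_it_i=\lambda f$ for some $\lambda\in\mathbb C$.

Suppose $\lambda\ne0$. Tensors of rank less than $a$ form a cone of dimension $ab-(b-a+1)\le g$. Tensors whose $t_i$ have a common zero form a cone of dimension at most $ab-a+2\le g$. Since $h^0(H)=g+1$, a general $f$ is not in the image of either cone.

Suppose $\lambda=0$. The bundle $T=\operatorname{coker}(M^{-1}\to V^\vee\otimes\mathcal O_S)$ has type $M$. The map $V^\vee\otimes\mathcal O_S\to N$ given by the $t_i$ factors through a non-zero map $T\to N$. By Proposition 5.2 this map is surjective, so the $t_i$ have no common zero. It is also injective on $V^\vee\subset H^0(T)$, so they are independent. ∎

Call a line bundle $A$ on $C$ *primitive* if $A$ and $K_C-A$ are both globally generated. Its Lazarsfeld–Mukai bundle is $E_A=\ker(H^0(A)\otimes\mathcal O_S\to A)^\vee$. By [La], there is an exact sequence
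$$0\to H^0(A)^\vee\otimes\mathcal O_S\to E_A\to K_C-A\to0,\tag{4}$$
and $E_A$ is globally generated with $c_1(E_A)=H$ and $H^1(E_A)=H^2(E_A)=0$. So $E_A$ is good of degree $2$. Applying the snake lemma to the evaluation maps in (4) gives
$$\ker\big(H^0(E_A)\otimes\mathcal O_S\to E_A\big)\cong E_{K_C-A}^\vee.\tag{5}$$

We use the following theorem of Lazarsfeld and Pareschi ([La], [Pa]; see the formulation in [LC2, §3]).

> If $C$ is a general curve in its linear system on a K3 surface, then every base point free complete linear series $A$ on $C$ satisfies $\dim\ker\mu_A=\dim\operatorname{End}(E_A)-1$.

We also need a way to recognize $L$.

**(∗)** *If $\operatorname{rk}E_A=a$ and $\operatorname{Hom}(N,E_A)\ne0$, then $A\cong L$. If $\operatorname{rk}E_A=b$ and $\operatorname{Hom}(M,E_A)\ne0$, then $A\cong K_C-L$.*

In the first case, (4) gives a non-zero map $K_C-L\to K_C-A$. So $A=L-Z$ for a divisor $Z\ge0$. Since $h^0(A)=a$ and $L$ is base point free, $Z=0$. The second case is proved in the same way.

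**Proposition 6.2.** *If $\mu_A$ is not injective, then $A\cong L$ or $A\cong K_C-L$.*

*Proof.* Assume first that $A$ is primitive. Then $E=E_A$ has a non-scalar endomorphism. A finite-dimensional complex algebra without non-zero nilpotents is a product of copies of $\mathbb C$. So either $E$ is decomposable, or it has an endomorphism $\varphi\ne0$ with $\varphi^2=0$.

*Case 1: $E=E_1\oplus E_2$.* Both summands are good, so we may assume
$$v(E_1)=(r_1,M,s_1),\qquad v(E_2)=(r_2,N,s_2).$$
By Lemma 5.1 they are stable, with $r_i,s_i\ge1$, $r_1s_1\le p+1$ and $r_2s_2\le q+1$. There are finitely many such numerical types. We count parameters for each, as in [LC2].

By (4), $C$ is the degeneracy locus of a subspace $\Lambda\subset H^0(E)$ of dimension $r_1+r_2$. Such subspaces form a Grassmannian of dimension $(r_1+r_2)(s_1+s_2)$.

Scaling $E_1$ gives an action of $\mathbb C^*$ on the Grassmannian that preserves the degeneracy locus. A fixed subspace splits as $\Lambda_1\oplus\Lambda_2$. Its determinant is then zero or a product of sections of $M$ and $N$. So the subspaces defining integral curves have one-dimensional orbits.

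Since $C$ is general in $|H|\cong\mathbb P^g$, we obtain
$$\begin{aligned}g&\le2(p+1-r_1s_1)+2(q+1-r_2s_2)+(r_1+r_2)(s_1+s_2)-1\\&=2p+2q+3+(r_1-r_2)(s_2-s_1).\end{aligned}$$
By (1), this gives
$$(r_1-r_2)(s_2-s_1)\ge pq+1-c>p(q-1)>(p-1)q.$$

If both factors are positive, they are at most $p$ and $q$ respectively, so they equal $p$ and $q$. Then $r_1=p+1$ and $E_2\cong N$, and (∗) gives $A\cong L$.

If both are negative, their absolute values are at most $q$ and $p$, and again equality holds. Then $r_2=q+1$ and $E_1\cong M$, and (∗) gives $A\cong K_C-L$.

*Case 2: $\varphi\neq0$ and $\varphi^2=0$.* Let $I=\operatorname{im}\varphi$, and let $Q$ be $E/I$ modulo torsion. Then $\varphi$ induces a surjection $Q\to I$, and both sheaves are good. Since $\deg E=2$, one of them has type $M$ and the other has type $N$, and the torsion of $E/I$ has finite length.

If $Q$ has type $M$, Proposition 5.2 gives $I\cong N$ and $\operatorname{rk}E=p+2=a$. So $A\cong L$ by (∗).

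Suppose instead that $Q$ has type $N$. Then $\bar I=\ker(E\to Q)=I^{\vee\vee}$ has type $M$. Put $U_1=H^0(\bar I)$ and $U_2=H^0(E)/U_1\subset H^0(Q)$, and define
$$G_1=\ker(U_1\otimes\mathcal O_S\to\bar I),\qquad G_2=\ker(U_2\otimes\mathcal O_S\to Q).$$
These sheaves are reflexive, hence locally free, and they have no sections. Off a finite set, both evaluation maps are surjections of vector bundles. So $G_1^\vee$ has type $M$ and $G_2^\vee$ has type $N$.

The map $Q\to\bar I$ induces $U_2\to U_1$, and hence a map $\psi:G_2\to G_1$. If $\psi$ were zero, $U_2\otimes\mathcal O_S\to U_1\otimes\mathcal O_S$ would factor through $Q$. It would then vanish, because $\operatorname{Hom}(Q,\mathcal O_S)=0$, and this would force $\varphi=0$. So $\psi\ne0$.

Proposition 5.2, applied to $\psi^\vee$, gives $\operatorname{rk}G_1=p+1$ and $G_2^\vee\cong N$. By (5) and the snake lemma there is an exact sequence
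$$0\to G_1\to E_{K_C-A}^\vee\to G_2$$
whose last map is surjective off a finite set. So $E_{K_C-A}$ has rank $a$ and receives a non-zero map from $N$. By (∗), $K_C-A\cong L$.

*Non-primitive $A$.* If $x$ is a base point of $A$, replace $A$ by $A-x$. If $x$ is a base point of $K_C-A$, replace $A$ by $A+x$. Each step embeds the old Petri kernel in the new one and increases $h^0+h^1$ by one. By Clifford's theorem the process ends at a primitive bundle, which must be $L$ or $K_C-L$. Up to Serre duality, it ends at $L$.

The bundle before the last step is then $L+x$ or $L-x$. Its non-zero Petri kernel lies in $V\otimes H^0(K_C-L-x)$ or in $H^0(L-x)\otimes W$, respectively. Both contradict Lemma 6.1. So $A$ was primitive. ∎

## 7. Proof of Theorem B(1)

Suppose $[C]\in P_{a',b'}$. The line bundle responsible has degree at most $g-1$, so it is $L$ by Proposition 6.2. Hence $a'-b'=a-b$ and $a'\le a$. Lemma 6.1 forces $a'=a$. Therefore **$GP_g$ coincides with $P_{a,b}$ in a neighbourhood of $[C]$.** It remains to show that $P_{a,b}$ has a single branch at $[C]$, of codimension $c$.

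The deformation space of the pair $(C,L)$ is smooth of dimension $4g-3$. Inside it, the locus $\mathcal W$ where $h^0\ge a$ is cut out by $ab$ equations. By [ACG, XXI.5], their differentials are independent if and only if the Gaussian map
$$\mu_1:\ker\mu_L\to H^0(2K_C),\qquad\sum s_i\otimes t_i\mapsto\sum t_i\,ds_i$$
is injective.

**Lemma 7.1.** *The map $\mu_1$ is injective.*

*Proof.* Let $\tau=\sum s_i\otimes t_i\in\ker\mu_1$, and write $\sum s_it_i=\lambda f$ on $S$. Trivialize $M$ and $N$ on an open cover, with transition functions $m_{\alpha\beta}$ and $n_{\alpha\beta}$. Put $h_{\alpha\beta}=m_{\alpha\beta}n_{\alpha\beta}$ and $\theta^\alpha=\sum t_i^\alpha\,ds_i^\alpha$. Then
$$\theta^\alpha=h_{\alpha\beta}\theta^\beta+\lambda f^\alpha\,d\log m_{\alpha\beta},\qquad df^\alpha=h_{\alpha\beta}\,df^\beta+f^\alpha\,d\log h_{\alpha\beta}.$$
So $\theta$ and $df$ define sections of the middle term of the twisted conormal sequence
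$$0\to\mathcal O_C\xrightarrow{\,df\,}\Omega_S(H)|_C\to\mathcal O_C(2K_C)\to0.$$

Since $\mu_1(\tau)=0$, we have $\theta|_C=\kappa\,df|_C$ for a constant $\kappa$. The forms $\eta^\alpha=(\theta^\alpha-\kappa\,df^\alpha)/f^\alpha$ are therefore regular, and
$$\eta^\alpha-\eta^\beta=\lambda\,d\log m_{\alpha\beta}-\kappa\,d\log h_{\alpha\beta}.$$
Hence $\lambda\,c_1(M)=\kappa\,c_1(H)$ in $H^1(\Omega_S)$. These two classes are independent, so $\lambda=\kappa=0$.

The $\eta^\alpha$ now glue to a global $1$-form on $S$, which must vanish. Thus $\sum s_it_i=0$ and $\sum t_i\,ds_i=0$ on $S$. This says that $\tau$, as a section of $M\boxtimes N$, vanishes doubly along the diagonal. By Proposition 4.1(3), $\tau=0$. ∎

So $\mathcal W$ is smooth at $(C,L)$, of dimension $4g-3-ab=3g-3-c$.

The relative Brill–Noether scheme is proper over the Kuranishi space of $C$. Every point of its fibre over $C$ has non-injective Petri map, because $ab>g$. By Proposition 6.2 that fibre is the single point $L$. So the projection is finite near $C$, and its image is an irreducible germ of codimension $c$. This proves Theorem B(1). ∎

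**Remark 7.2.** The usual convention $d\le g-1$ is necessary in Theorem A. In genus $18$, let $L$ have $(h^0,h^1)=(4,5)$. A tensor in $\ker\mu_L$ involves at most four sections of $K_C-L$, so the curve lies in $GP^3_{18,18}$. That locus has $\rho=6$, but it contains a codimension two component of $GP_{18}$.

## 8. Proof of Theorem C

By Theorem B, $GP_g$ has pure codimension one exactly when there is no admissible pair in genus $g$. Call such a genus *pure*.

An integer $a\ge4$ is the first entry of an admissible pair if and only if the least non-negative residue $c$ of $-g$ modulo $a$ satisfies
$$2\le c\le a-2\qquad\text{and}\qquad g\ge(a-1)(a+c).\tag{6}$$
Here the last inequality restates $b\ge a+c-1$.

Let $n_0$ be the largest integer with $2(n_0-1)^2\le g$, so that $g<2n_0^2$. For $a\le n_0$, the second condition in (6) follows from the first. So if $g$ is pure, then
$$g\equiv\varepsilon_n\pmod n\quad\text{with }\varepsilon_n\in\{0,1,-1\},\qquad\text{for all }3\le n\le n_0.$$
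Moreover $\varepsilon_n=\varepsilon_{n'}$ whenever $n$ divides $n'$. We now find the pure genera in each range.

**$g\ge392$, so $n_0\ge15$.** Using $12$ and $15$ we get $\varepsilon_3=\varepsilon_4=\varepsilon_5=:\varepsilon$. So $g-\varepsilon$, which is positive and at most $2n_0^2$, is divisible by every multiple of $3$, $4$ or $5$ up to $n_0$. Each of the following cases is therefore impossible.

* If $n_0\ge60$, the largest powers of $2$, $3$ and $5$ up to $n_0$ have product greater than $n_0^3/30\ge2n_0^2$.
* If $33\le n_0<60$, then $g-\varepsilon$ is divisible by $27720>2n_0^2$.
* If $21\le n_0\le32$, it is divisible by $2520>2n_0^2$.
* If $15\le n_0\le20$, it is divisible by $360$, so $g\in\{719,720,721\}$. These fail modulo $11$.

**$242\le g<392$, so $n_0\ge12$.** Now $\varepsilon_8=\varepsilon_9$, so $g\in\{287,288,289,359,360,361\}$. The first fails modulo $5$, and the others fail modulo $11$.

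**$128\le g<242$, so $n_0\ge9$.** Both $\varepsilon_8$ and $\varepsilon_9=\varepsilon_6$ vanish exactly when $g$ is even. Hence $g\equiv0,\pm1,\pm17\pmod{72}$, which leaves nine values. The values $143,217,233$ fail modulo $5$, and $144,145,199,215$ fail modulo $7$. The values $161$ and $216$ have the admissible pairs $(11,15)$ and $(10,22)$.

**$50\le g<128$, so $n_0\ge6$.** The conditions modulo $4$, $5$ and $6$ leave twenty values. Fifteen of them satisfy (6):

* with $a=7$: $60,61,79,89,95,96,101,109,115,121$;
* with $a=8$: $84,85,91,125$;
* with $a=9$: $120$.

For the other five, the table gives $c$ for every $a\ge4$ with $(a-1)(a+2)\le g$.

| $g$ | $a=4$ | $5$ | $6$ | $7$ | $8$ | $9$ | $10$ |
|---|---|---|---|---|---|---|---|
| 55 | 1 | 0 | 5 | 1 | | | |
| 59 | 1 | 1 | 1 | **4** | | | |
| 65 | 3 | 0 | 1 | **5** | | | |
| 71 | 1 | 4 | 1 | 6 | 1 | | |
| 119 | 1 | 1 | 1 | 0 | 1 | **7** | 1 |

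Only the bold entries satisfy $2\le c\le a-2$. They would require $g\ge66$, $g\ge72$ and $g\ge128$, respectively. So these five genera are pure.

**$g<50$.** Here (6) forces $a\le6$. The genera with an admissible pair are:

* with $a=4$: $18,22,26,30,34,38,42,46$;
* with $a=5$: $28,32,33,37,38,42,43,47,48$;
* with $a=6$: $40,45,46$.

The remaining genera are exactly those listed in Theorem C.

Finally, suppose $GP_g$ has a component of codimension $k\ge2$. By Theorem B(2), it is a component of an admissible $P_{a,b}$. Steffen [St] proved that every component of a Brill–Noether locus has codimension at most $-\rho$, so $k\le c$. By (6),
$$g\ge(a-1)(a+c)\ge2(c+1)^2\ge2(k+1)^2.$$
Conversely, $(k+2,\,2k+1)$ is admissible in genus $2(k+1)^2$ with $c=k$. Theorem B(1) then gives a component of codimension $k$. ∎
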